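\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\EE{\mathbb{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\Sine{\mathrm{Sine}_\beta}
\newcommand\dist{\operatorname{dist}}
\newcommand\Op{O_{\prec}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title[Random matrix statistics without randomness]{Random matrix statistics for a deterministic Schr\"odinger operator, and for deterministic Jacobi matrices}
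\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the eigenvalues of a single explicit Schr\"odinger operator have $\Sine$ local statistics. A coupling constant selects $\beta>0$, and $\beta=2$ gives the GUE spacing law. The same holds for the tridiagonal G$\beta$E model with its noise replaced by Legendre symbols, and there the characteristic polynomial converges locally to the stochastic zeta function. Only the point of observation is random.
\end{abstract}
\maketitle

\section{Introduction}
This paper establishes the local eigenvalue statistics of the G$\beta$E, for every $\beta>0$, in two models that contain no randomness. The first is one fixed operator with discrete spectrum. The second is a deterministic version of the Jacobi matrices studied by Augeri, Butez and Zeitouni \cite{ABZ}. We describe the limit first, and then the models.

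Let $W$ be a complex Brownian motion with standard real and imaginary parts. For $\lambda\in\RR$, consider
\begin{equation}\label{sse}
d\alpha_\lambda=\lambda\tfrac{\beta}{4}e^{-\beta t/4}\,dt+\Re\big[(e^{-i\alpha_\lambda}-1)\,dW\big],\qquad \alpha_\lambda(0)=0.
\end{equation}
By \cite[Theorem 1 and Section 2]{VV}, the limit $N(\lambda)=\alpha_\lambda(\infty)/2\pi$ exists and is an integer a.s. It is the counting function of the point process $\Sine$, the bulk limit of the G$\beta$E. This process is simple, stationary and symmetric under reflection, with intensity $1/2\pi$. For $\beta=1,2,4$ it is the bulk limit of the GOE, GUE and GSE.

For $j\ge3$ set
\[
x_j=(j^2\log\log j)^{1/3},\qquad b_j=(-1)^j\frac{2}{\sqrt\beta}\sqrt{x_{j+1}-x_j},
\]
and consider on $L^2(0,\infty)$, with a Dirichlet condition at $0$, the operator
\begin{equation}\label{defH}
\cH=-\frac{d^2}{dx^2}+x+\sum_{j\ge3}b_j\,\delta(x-x_j).
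\end{equation}
The function $V(x)=\sum_{x_j\le x}b_j$ is bounded. Hence $\cH$ is well defined by the form $\int(|u'|^2+x|u|^2-2V\Re u'\bar u)$, is bounded below, and has compact resolvent. Let $E_1<E_2<\cdots$ be its positive eigenvalues, and unfold them by $\xi_k=\frac43E_k^{3/2}$. Here is the main result.

\begin{theorem}\label{thmS}
Let $\Xi$ be uniform on $[0,n]$. As $n\to\infty$, the point process $\sum_k\delta_{\xi_k-\Xi}$ converges in law to $\Sine$.
\end{theorem}

We turn to the matrices. Given real numbers $b_1,\dots,b_n$, which may depend on $n$, let
\[
J_n=\begin{pmatrix}b_1&\sqrt1&&\\ \sqrt1&b_2&\ddots&\\ &\ddots&\ddots&\sqrt{n-1}\\ &&\sqrt{n-1}&b_n\end{pmatrix},
\]
and let $z_1<\dots<z_n$ be the eigenvalues of $J_n/\sqrt n$. Call a uniformly bounded sequence of functions $\chi_n:\ZZ\to\RR$ \emph{white} if $\chi_n$ has an odd prime period $q_n$, sums to zero over a period, and
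\begin{equation}\label{white}
\frac1{q_n}\sum_{k=1}^{q_n}\chi_n(k)\chi_n(k+l)\underset{n\to\infty}{\longrightarrow}\frac4\beta\,\mathbf 1_{l=0}\qquad\text{for each }l\in\ZZ .
\end{equation}
This forces $q_n\to\infty$.

\begin{assumption}\label{ass}
The $b_k$ are bounded uniformly in $k$ and $n$. There are integers $0\le k_n\le n$ and white sequences $\chi_n,\chi_n'$, with periods at most $(\log n)^{1/3}$, such that $b_k=\chi_n(k)$ for $k_n<k\le n$ and $b_k=\chi_n'(k)$ for $n/\log n\le k\le k_n$.
\end{assumption}

\begin{theorem}\label{thmJ}
Let Assumption \ref{ass} hold, and let $Z$ have any fixed density on $(-2,2)$. Then the points $n\sqrt{4-Z^2}\,(z_k-Z)$, $1\le k\le n$, converge in law to $\Sine$.
\end{theorem}

\begin{remark}[Legendre symbols]
Let $q(k)$ be the largest prime not exceeding $\max\{3,(\log k)^{1/3}\}$, and put
\[
b_k=\frac2{\sqrt\beta}\Big(\frac{k}{q(k)}\Big).
\]
For large $n$, $q(k)$ takes at most two values on $[n/\log n,n]$. Also $\sum_{k=1}^q\big(\frac{k(k+l)}q\big)=-1$ when $q\nmid l$. So Assumption \ref{ass} holds, and the $J_n$ are the truncations of one explicit infinite matrix. The prefactors $2,\sqrt2,1$ give GOE, GUE and GSE statistics respectively.
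\end{remark}

The consequence for spacings is a statement with no probability in it. Let $\nu_\beta$ be the gap distribution of $\Sine$, characterized by $2\pi\PP(N(s)=0)=\int(g-s)_+\,\nu_\beta(dg)$ for $s\ge0$. For $\beta=2$ it is the Gaudin--Mehta law, scaled to have mean $2\pi$.

\begin{corollary}\label{corgap}
For the operator $\cH$, the measures $\frac1n\sum_{k<n}\delta_{\xi_{k+1}-\xi_k}$ converge weakly to $\nu_\beta$. The same holds for $J_n$ under Assumption \ref{ass}, with $\xi_k=n\int_0^{z_k}\sqrt{(4-z^2)_+}\,dz$.
\end{corollary}

Finally, let $D_n(z)=\det(z-J_n/\sqrt n)$. The stochastic zeta function is the random entire function $\zeta_\beta(w)=\lim_{r\to\infty}\prod_{\lambda\in\Sine,\,|\lambda|<r}(1-w/\lambda)$, see \cite{CNN} and \cite[Theorem 1]{VVz}.

\begin{theorem}\label{thmD}
In the setting of Theorem \ref{thmJ}, with $\rho(z)=\sqrt{4-z^2}$,
\[
e^{-wZ/(2\rho(Z))}\,\frac{D_n\big(Z+w/(n\rho(Z))\big)}{D_n(Z)}\longrightarrow\zeta_\beta(w)
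\]
in law, for the topology of locally uniform convergence in $w\in\CC$.
\end{theorem}

A prescribed spectrum is of course realized by a diagonal operator. The content of the theorems is that the coefficients are elementary, and that nothing is selected from an ensemble or from a set of full measure.

The results have three limitations. The models have no chaotic classical limit, so Theorem \ref{thmS} is not a case of the conjecture of Bohigas, Giannoni and Schmit. The proof needs a slowly growing number of resonances, so it yields only very slow convergence, and it does not reach equally spaced $x_j$ or periods comparable to $n$. Lastly, we prove convergence in law, and not convergence of correlation functions.

\subsection{Related work}
The tridiagonal model of the G$\beta$E is due to Dumitriu and Edelman \cite{DE}. Its bulk limit was found by Valk\'o and Vir\'ag \cite{VV}, and the circular analogue by Killip and Stoiciu \cite{KS}. The process $\Sine$ also arises for random Schr\"odinger operators with decaying potentials \cite{KVV,Nak}. The operator \eqref{defH} is the stochastic Airy operator of \cite{RRV}, with Brownian motion replaced by an alternating path of the same quadratic variation. The characteristic polynomial of Jacobi matrices with general independent entries is studied in \cite{ABZ,AZ}. The analogue of Theorem \ref{thmD} for the G$\beta$E is due to Lambert and Paquette \cite{LP}. All these works rely on independent noise, or on strongly mixing noise.

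Random matrix statistics are expected to be common in deterministic systems \cite{BGS}. As recalled in \cite{Moy}, that conjecture has not been proved for any individual system. Adhikari and Lemm \cite{AL} prove a local law for matrices built from few random variables. Closest in spirit is the recent physics paper of Kudler-Flam and Labbedi \cite{KL}. They replace the Gaussian entries of the tridiagonal GUE by deterministic functions built from primes, so as to mimic the stochastic Airy operator at the edge. We are not aware of an earlier proof of $\Sine$ statistics, for any $\beta$, for the spectrum of an individual Schr\"odinger operator given by a closed formula.

Several ingredients have precedents. For periodic potentials in a constant field, the reduction to a discrete system indexed by resonances goes back to Buslaev \cite{Bus}, and was made rigorous by Perelman \cite{Per} and by Frank and Larson \cite{FL}. Energy averaging through a linear flow on a torus appears in Barra and Gaspard \cite{BG}. The recursion \eqref{defG} is the Pr\"ufer recursion of \cite{KS}. Counting eigenvalues by matching two phase functions follows \cite{VV}, where the two halves of the matrix are independent; here they are not. The linear independence in Lemma \ref{lemtan} is a variant of Chowla's theorem \cite{Ch}. Section \ref{secD} is close in spirit to Aizenman and Warzel \cite{AW}.

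\subsection{Notation}
The large parameter is $n$. We write $A\prec B$, or $A=\Op(B)$, if $|A|\le n^{o(1)}B$ uniformly in the running variables. Constants may depend on $\beta$, on the bound for $b$, and on the data $s_*,I$ fixed below, unless they are called absolute. We view $\CC$ as $\RR^2$, and a \emph{rotation} is multiplication by a number of modulus one. The real-linear map
\[
B(r,U)c=c\cosh r+e^{iU}\bar c\,\sinh r,\qquad r\ge0,\ U\in\RR,
\]
has determinant $1$ and norm $e^r$, and $B(r,U)e^{i\varrho}=e^{i\varrho}B(r,U-2\varrho)$. We set $X=n^{1/100}$.

We often use the following bound, obtained by expanding the product. If all products of consecutive maps $P_j$ have norm at most $\Gamma\ge1$, and $\sum_j\|P_j'-P_j\|\le e$, then
\begin{equation}\label{stab}
\Big\|\prod P_j'-\prod P_j\Big\|\le\Gamma(\exp(\Gamma e)-1).
\end{equation}

\section{The recursion, the regimes, and an outline of the proof}
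We treat the matrices, called model (J), and the operator, called model (S), in parallel. In (S) put $T=n^{2/3}$. The energy $E$ and the position are measured by macroscopic variables $z$ and $s$, as follows.
\[
\begin{array}{c|c|c|c|c|c|c}
&E&s&p(s,z)&\text{wall}&\rho(z)&\text{range of }z\\ \hline
\text{(J)}&z\sqrt n&k/n&\sqrt{4s-z^2}&s=1&\sqrt{4-z^2}&(0,2)\\
\text{(S)}&zT&x/T&2\sqrt{z-s}&s=0&2\sqrt z&(0,\infty)
\end{array}
\]
Negative $z$ in (J) reduces to positive $z$. Indeed, changing $b$ to $-b$ reflects the spectrum and preserves Assumption \ref{ass}.

The momentum $p$ equals $\rho(z)$ at the wall and vanishes at the \emph{turning point}. Put
\[
\tau(s,z)=1-\frac{p(s,z)}{\rho(z)},\qquad \mathfrak t(\tau)=\frac4\beta\log\frac1{1-\tau},\qquad \xi(z)=n\int_0^z\rho .
\]
Define $z[\lambda]$ by $\xi(z[\lambda])=\xi(z)+\lambda$, so that $z[\lambda]=z+\lambda/(n\rho(z))+O(\lambda^2/n^2)$.

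By the \emph{part beyond $s$} we mean the upper left corner of $J_n$ of size $sn+O(1)$, or the Dirichlet restriction of $\cH$ to $[sT,\infty)$. For an interval $I$,
\begin{equation}\label{weyl}
\#\{\text{eigenvalues }z\in I\text{ of the part beyond }s\}=\frac n{2\pi}\int_Ip(s,z)\,dz+o(n),
\end{equation}
where $p=0$ if the radicand is negative. For $b=0$ this is the classical law for the zeros of the Hermite polynomials and of the Airy function. In (J), $b$ moves each $z_k$ by $O(n^{-1/2})$. In (S), one uses the min-max principle and
\begin{equation}\label{formbd}
\Big|\int2V\Re u'\bar u\Big|\le\delta\|u'\|^2+\delta^{-1}\|V\|_\infty^2\|u\|^2,\qquad\delta>0 .
\end{equation}

Fix a position $s_*$ and a compact interval $I$ such that $0<p(s_*,z)<\rho(z)$ on $I$. The \emph{cut} is the site $K=\lfloor s_*n\rfloor$ in (J), and the point $x_*=s_*T$ in (S). Let $u$ be a real solution of the eigenvalue equation that satisfies the boundary condition at the wall. Between the wall and the cut, we express $u$ through a WKB wave $w$ and a complex amplitude $c$.

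\smallskip
\emph{Model (J).} Let $\theta(x)=\arccos(E/2\sqrt x)$ and $P(x)=\sqrt{4x-E^2}=2\sqrt x\sin\theta(x)$. Put
\[
\Theta_k=-\int_{k-1/2}^{n+1/2}\theta(x)\,dx,\qquad w_k=P(k-\tfrac12)^{-1/2}e^{i\Theta_k}.
\]
Taylor's formula and the identity $P'/P=1/(2x)+\theta'\cot\theta$ give
\[
\sqrt{k-1}\,w_{k-1}+\sqrt k\,w_{k+1}=\big(E+O(n^{-3/2})\big)w_k,\qquad \sqrt k\,\Im(\bar w_kw_{k+1})=\tfrac12+O(n^{-2}).
\]
Define $c_k$ by $u_k=\Re(\bar c_kw_k)$ and $u_{k+1}=\Re(\bar c_kw_{k+1})$. Since $u_{n+1}=0$ and $w_{n+1}>0$, we may normalize $c_n=i$. The difference $c_{k-1}-c_k$ is a real multiple of $iw_k$, and the eigenvalue equation at $k$ shows that it equals $2ib_ku_kw_k+O(n^{-2})|c_k|$. Thus the step from $c_k$ to $c_{k-1}$ is
\begin{equation}\label{step}
c\longmapsto c+i\gamma\,(c+e^{2i\Theta}\bar c)+\Op(n^{-2})|c|,
\end{equation}
with $\gamma=b_k/P(k-\frac12)$ and $\Theta=\Theta_k$.

\smallskip
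\emph{Model (S).} Take $u(0)=0$ and $u'(0)=1$, and let $u'$ denote the right derivative. Put
\[
\Theta(x)=\int_0^x\sqrt{E-x'}\,dx',\qquad w=(E-x)^{-1/4}e^{i\Theta}.
\]
Then $\Im(\bar ww')=1$ and $w''+(E-x)w=O(T^{-2})w$. Define $c(x)$ by $u=\Re(\bar cw)$ and $u'=\Re(\bar cw')$. Between the points $x_j$ we have $c'=O(T^{-5/2})|c|$. At $x_j$ the derivative $u'$ jumps by $b_ju$, so $c$ jumps by $ib_juw$. Let
\[
x_-=T/\sqrt{\log\log T}.
\]
On $[x_-,x_*]$ we have $x_{j+1}-x_j\prec T^{-1/2}$. So the step across one cell is again \eqref{step}, now with $\gamma=b_j/(2\sqrt{E-x_j})$ and $\Theta=\Theta(x_j)$.

\smallskip
In both models the main term of \eqref{step} has determinant one, the error is real-linear in $c$, and
\begin{equation}\label{zdep}
\gamma\prec n^{-1/2},\qquad\partial_z\gamma\prec n^{-1/2},\qquad 2\partial_z\Theta=n\rho(z)\tau(s,z)+O(1),\qquad\partial_z^2\Theta=O(n).
\end{equation}
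The \emph{phase function} is
\[
\varphi_n(z)=2\Theta-2\arg c\quad\text{at the cut},
\]
with the argument chosen continuously in $z$.

\subsection{The three regimes}
The cut will be placed at a small macroscopic distance from the turning point. This separates the following regimes.
\begin{itemize}
\item \emph{The wall regime}, $x\le x_-$, which occurs only in (S). Here we show only that $\arg c$ varies slowly with the energy.
\item \emph{The oscillatory regime}, from the wall regime (or the wall) to the cut. It produces the limit \eqref{sse}, and is analyzed in Section \ref{secosc}.
\item \emph{The turning regime}, beyond the cut. It carries a small fraction of the density of states, and is handled by complex analysis in Section \ref{secturn}.
\end{itemize}

\subsection{Outline of the proof}
The coefficients $b$ are locally periodic, so the perturbation in \eqref{step} averages out, except near finitely many \emph{resonances}. There the local wavelength matches a harmonic of $b$. The $m$-th resonance acts as a map $B(r_m,U_m)$ with $r_m$ small. When the energy moves from $z$ to $z[y]$, the angle $U_m$ moves to $U_m+y\tau_m$, where $\tau_m$ is the value of $\tau$ at the resonance.

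The frequencies $\tau_m$ are rationally independent, in a quantitative sense. In (J) this comes from Dirichlet's theorem $L(1,\chi)\ne0$. In (S) it comes from the slow variation of $\log\log j$. One random energy therefore produces many independent uniform angles, and these drive \eqref{sse}.

The two outer regimes depend on the same random energy, and could a priori conspire with these angles. We exclude this by the ergodic theorem for the wall regime, and by L\"owner's lemma on inner functions for the turning regime.

\subsection{Auxiliary propositions and proofs of Theorems \ref{thmS} and \ref{thmJ}}
In the next three statements $Z$ is uniform on $I$.

\begin{proposition}\label{proposc}
For $\lambda_1,\dots,\lambda_d\in\RR$, the vector $(\varphi_n(Z[\lambda_i])-\varphi_n(Z))_{i\le d}$ converges in law to $(\alpha_{\lambda_i}(t))_{i\le d}$, evaluated at $t=\mathfrak t(\tau(s_*,Z))$, with $\alpha$ independent of $Z$.
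\end{proposition}

\begin{proposition}\label{propturn}
Fix $z_*$ and $s_*$ with $\kappa:=p(s_*,z_*)/\rho(z_*)\in(0,1)$, and fix $\delta,\Lambda>0$. For $\eta$ small enough and $I=[z_*-\eta,z_*+\eta]$, there are continuous increasing functions $\Psi_n$ with the following properties. The eigenvalues are exactly the $z$ with $\Psi_n(z)\in2\pi\ZZ$. For large $n$ and $|\lambda|\le\Lambda$,
\begin{gather}
\PP\big(\dist(\Psi_n(Z),2\pi\ZZ)\le4\delta\big)\le12\delta,\label{anti}\\
\PP\big(|(\Psi_n-\varphi_n)(Z[\lambda])-(\Psi_n-\varphi_n)(Z)|>3\delta\big)\le C\Lambda\kappa/\delta,\label{slow}
\end{gather}
where $C$ is absolute.
\end{proposition}

\begin{proposition}\label{propwall}
In \textup{(S)}, let $\vartheta(z)$ be a continuous branch of $2\arg c(x_-)$. For each $\Lambda>0$, $\sup_{|\lambda|\le\Lambda}|\vartheta(Z[\lambda])-\vartheta(Z)|\to0$ in probability.
\end{proposition}

Proposition \ref{propwall} is used only in the proof of Proposition \ref{proposc}.

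\begin{proof}[Proof of Theorems \ref{thmS} and \ref{thmJ}]
Let $N_n(\lambda)$ be the signed number of eigenvalues between $Z$ and $Z[\lambda]$. It suffices to show that the finite-dimensional distributions of $N_n$ converge to those of $N$, whenever $Z$ has a density on the range of $z$. In Theorem \ref{thmS} we take $Z=\xi^{-1}(\Xi)$, whose density does not depend on $n$.

Fix $\lambda_1,\dots,\lambda_d\in[-\Lambda,\Lambda]$, integers $l_1,\dots,l_d$, and $\delta>0$. Choose $\kappa<1/2$ so small that $\Lambda\kappa\le\delta^2$ and that, with probability at least $1-\delta$,
\[
|\alpha_{\lambda_i}(t)-2\pi N(\lambda_i)|<\delta\qquad\text{for all }i\text{ and all }t\ge\mathfrak t(1-2\kappa).
\]
Given $z_*$, choose $s_*$ with $p(s_*,z_*)=\kappa\rho(z_*)$, and let $Z$ be uniform on $[z_*-\eta,z_*+\eta]$ with $\eta$ small.

Suppose that $|\varphi_n(Z[\lambda_i])-\varphi_n(Z)-2\pi l_i|<\delta$, and that neither event in \eqref{anti}, \eqref{slow} occurs. Then the increment of $\Psi_n$ is within $4\delta$ of $2\pi l_i$, while $\Psi_n(Z)$ is more than $4\delta$ away from $2\pi\ZZ$. Hence $N_n(\lambda_i)=l_i$. Propositions \ref{proposc} and \ref{propturn} thus give
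\begin{equation}\label{liminf}
\liminf_{n\to\infty}\PP\big(N_n(\lambda_i)=l_i\ \forall i\big)\ge\PP\big(N(\lambda_i)=l_i\ \forall i\big)-Cd\delta,
\end{equation}
with $C$ absolute.

This holds for every $z_*$ and all small $\eta$. By Vitali's covering theorem, any interval is, up to a null set, a countable disjoint union of such intervals. By Fatou's lemma, \eqref{liminf} holds for $Z$ uniform on any interval. Approximation in $L^1$ extends it to any density. Now let $\delta\to0$. A lower bound of this kind for every $(l_i)\in\ZZ^d$ implies convergence in law.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corgap}]
Let $\nu_n$ be the empirical gap measure. Take $\Xi$ uniform on $[0,\xi_n]$ in (S), and on $[-\pi n,\pi n]$ in (J). By \eqref{weyl}, the probability that $(\Xi,\Xi+s]$ contains no $\xi_k$ is $\frac1{2\pi}\int(g-s)_+\,\nu_n(dg)+o(1)$. So $\int(g-s)_+\,d\nu_n\to\int(g-s)_+\,d\nu_\beta$ for all $s>0$. These functions of $s$ are convex, so their derivatives $-\nu_n((s,\infty))$ converge at every point where the limit is differentiable.
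\end{proof}

\section{The oscillatory regime -- proof of Proposition \ref{proposc}}\label{secosc}
We prove two general statements, one deterministic and one probabilistic, and then apply them to both models.

\subsection{Crossing the resonances}
Let $j_-\le j_+$ be integers with $j_+-j_-\prec n$. Let $\Phi\in C^3$ and $\tau\in C^1$ be real functions on $[j_-,j_+]$, and let $d_j,v_j\in\CC$. Assume that
\begin{equation}\label{hyp}
\begin{gathered}
|\Phi''|=n^{-1+o(1)},\qquad\Phi'''\prec n^{-2},\qquad\tau'\prec n^{-1},\qquad |1+d_j|^2-|v_j|^2=1,\\
d_j\prec n^{-1},\qquad v_j\prec n^{-1/2},\qquad v_{j+1}-v_j\prec n^{-3/2},
\end{gathered}
\end{equation}
and that
\begin{equation}\label{ends}
\dist(\Phi'(j_\pm),2\pi\ZZ)\ge n^{-1/3}.
\end{equation}
For $|y|\le2X$, let $P_j(y)$ be real-linear maps with
\begin{equation}\label{Pj}
P_j(y)c=(1+d_j)c+v_je^{i(\Phi(j)+y\tau(j))}\bar c+\Op(X^2n^{-3/2})|c| .
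\end{equation}
The \emph{resonances} are the real points $j_1<\dots<j_M$ at which $\Phi'\in2\pi\ZZ$. Put
\[
\tau_m=\tau(j_m),\qquad\eps_m^2=2|v_{\lfloor j_m\rfloor}|^2/|\Phi''(j_m)| .
\]

\begin{proposition}\label{propres}
Suppose that $\max_m\eps_m\to0$ and $\sum_m\eps_m=o(\log n)$. Then there are real numbers $\varrho$, $U_m$ and $r_m=(\sqrt\pi+o(1))\eps_m$, none depending on $y$, such that uniformly in $|y|\le2X$,
\begin{equation}\label{model}
P_{j_+-1}(y)\cdots P_{j_-}(y)=e^{i\varrho}B(r_M,U_M+y\tau_M)\cdots B(r_1,U_1+y\tau_1)+\Op(n^{-2/25}).
\end{equation}
\end{proposition}

A single resonance is described by the Landau--Zener equation. We need only the following estimate for it.

\begin{lemma}\label{lemLZ}
Let $0\le\eps\le1$ and $R\ge1$. The flow of $c'=\eps e^{\pm it^2}\bar c$ between any two times has norm bounded by an absolute constant. The flow from $-R$ to $R$ is a rotation composed with some $B(r,U)$, where $\sinh r=\eps\big(\sqrt\pi+O(\eps^{1/4}+R^{-1})\big)$.
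\end{lemma}
\begin{proof}
By conjugation we may take the sign $+$. The equation is trace free, so the flow has determinant one, and is therefore a rotation composed with some $B(r,U)$.

For $|t|\ge1$ put $\tilde c=c-\eps e^{it^2}\bar c/(2it)$. Then
\[
\tilde c'=\frac{i\eps^2}{2t}\,\tilde c+O(\eps t^{-2})|\tilde c| .
\]
So on any interval contained in $\{|t|\ge R_1\}$, with $R_1\ge1$, the flow is a rotation up to $O(\eps/R_1)$. This gives the uniform bound.

Now take $R_1=\min(R,\eps^{-1/4})$. The flow on $[-R_1,R_1]$ is
\[
c\mapsto c+\eps\bar c\int_{-R_1}^{R_1}e^{it^2}dt+O(\eps^2R_1^2)|c|,
\]
and the integral has modulus $\sqrt\pi+O(1/R_1)$. Composing with rotations does not change the modulus of the coefficient of $\bar c$. Hence $\sinh r=\sqrt\pi\eps+O(\eps/R_1+\eps^2R_1^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propres}]
Let $\ell=n^{3/5}$, and call $\{j:|j-j_m|\le\ell\}$ the $m$-th zone. By \eqref{hyp} and \eqref{ends}, we have $M\prec1$, and the zones are disjoint and contained in $(j_-,j_+)$.

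\smallskip\noindent\textbf{Step 1: inside a zone.}
Let $h=|\Phi''(j_m)/2|^{1/2}$ and $t_j=h(j-j_m)$. For integers $j$ in the zone, Taylor's formula gives
\[
v_je^{i(\Phi(j)+y\tau(j))}=\eps_mh\,e^{i(U+y\tau_m)}e^{\pm it_j^2}+\Op(n^{-7/10}),
\]
with $U$ independent of $j$ and $y$. The largest error is $|v_j|\ell^3n^{-2}$, from the cubic term. Hence $P_j(y)$ is within $\Op(n^{-7/10})$ of the flow of
\[
c'=\eps_me^{i(U+y\tau_m)}e^{\pm it^2}\bar c
\]
from $t_j$ to $t_{j+1}$. This equation is conjugate to that of Lemma \ref{lemLZ}, by the rotation through $(U+y\tau_m)/2$.

Apply the lemma with $R=h\ell=n^{1/10+o(1)}$, and use \eqref{stab}. The product over the zone equals $e^{i\varrho_m}B(r_m,U_m+y\tau_m)+\Op(n^{-1/10})$. Here $\varrho_m,U_m,r_m$ do not depend on $y$, and $r_m=(\sqrt\pi+o(1))\eps_m$.

\smallskip\noindent\textbf{Step 2: between zones.}
Consider a maximal stretch of indices outside the zones, and put $D_j=n\dist(\Phi'(j),2\pi\ZZ)$. The function $\Phi'$ is monotone, with speed $n^{-1+o(1)}$. With \eqref{ends}, this gives $n^{3/5-o(1)}\le D_j\le\pi n$ and $\sum_jD_j^{-2}\prec n^{-3/5}$.

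Let $\Delta_j=\Phi(j+1)-\Phi(j)$ and $f_j=v_j/(e^{i\Delta_j}-1)$. At the end of the stretch, repeat the last value of $f_j$. By \eqref{hyp},
\[
f_j\prec\sqrt n/D_j\prec n^{-1/10},\qquad f_{j+1}-f_j\prec\sqrt n/D_j^2 .
\]
Write $\omega_j=e^{i(\Phi(j)+y\tau(j))}$, so that $\omega_{j+1}=e^{i\Delta_j}\omega_j+\Op(X/n)$. For a solution of $c_{j+1}=P_j(y)c_j$, set $\tilde c_j=c_j-f_j\omega_j\bar c_j$. Put
\[
\sigma_j=1+d_j-f_je^{i\Delta_j}\bar v_j,\qquad e_j=X^2\sqrt n/D_j^2 .
\]
Since $v_j-f_je^{i\Delta_j}=-f_j$, substitution gives
\[
\tilde c_{j+1}=\sigma_jc_j-f_j\omega_j\bar c_j+\Op(e_j)|c_j|=\sigma_j\tilde c_j+\Op(e_j)|\tilde c_j| .
\]
The second equality uses $(\sigma_j-1)f_j\prec\sqrt n/D_j^2$.

The map $c_j\mapsto\tilde c_j$ has determinant $1-|f_j|^2$. So $\tilde c_j\mapsto\tilde c_{j+1}$ has determinant $1+\Op(e_j)$, and therefore $|\sigma_j|=1+\Op(e_j)$. Also $\sum_je_j\prec X^2n^{-1/10}=n^{-2/25}$. By \eqref{stab}, the product over the stretch is within $\Op(n^{-2/25})$ of the rotation through $\sum_j\arg\sigma_j$. This angle does not depend on $y$.

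\smallskip\noindent\textbf{Step 3: composition.}
Products of consecutive approximating maps have norm at most $\exp(\sum r_m)=n^{o(1)}$. Apply \eqref{stab} once more. Then move all rotations to the left, which changes only the $U_m$.
\end{proof}

\subsection{From one random energy to Brownian motion}
Let $Q=Q(n)\to\infty$ with $Q\le(\log n)^{1/3}$, and set $H=\lceil\exp(Q^{2/3})\rceil$. For each $n$, suppose we are given $M\le Q$, numbers $0\le\tau_1<\dots<\tau_M<1$ and $r_m\ge0$, a vector $U\in\RR^M$, and a continuous real function $\vartheta_n$. Let $y$ be uniform on $[0,X]$. We impose three conditions.
\begin{itemize}
\item[(C1)] $\max_mr_m\to0$, $\ \tau_M\to\tau_*\in(0,1)$, and $\max_m\big|\sum_{l\le m}2r_l^2-\mathfrak t(\tau_m)\big|\to0$.
\item[(C2)] $|\sum_mk_m\tau_m|\ge n^{-1/200}$ for all $k\in\ZZ^M$ with $0<\max_m|k_m|\le H$.
\item[(C3)] $\vartheta_n(y+\lambda)-\vartheta_n(y)\to0$ in probability, for every $\lambda\in\RR$.
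\end{itemize}
For $V\in(\RR/2\pi\ZZ)^M$ and $\vartheta\in\RR$, define $G(V,\vartheta)=g_M$ by
\begin{equation}\label{defG}
g_0=\vartheta,\qquad g_m=g_{m-1}+2\Im\log\big(1+e^{i(V_m-g_{m-1})}\tanh r_m\big).
\end{equation}
If $2\arg c=\vartheta$, then $G(V,\vartheta)$ is twice an argument of $B(r_M,V_M)\cdots B(r_1,V_1)c$. The map $G(V,\cdot)$ is increasing and commutes with translation by $2\pi$. Write $\boldsymbol\tau=(\tau_m)$ and $G_n(y)=G(U+y\boldsymbol\tau,\vartheta_n(y))$.

\begin{proposition}\label{propBM}
Under \textup{(C1)--(C3)}, the vector $\big(\lambda_i\tau_*-G_n(y+\lambda_i)+G_n(y)\big)_{i\le d}$ converges in law to $\big(\alpha_{\lambda_i}(\mathfrak t(\tau_*))\big)_{i\le d}$.
\end{proposition}
\begin{proof}
\textbf{Step 1: equidistribution.}
By (C1) and the Cauchy--Schwarz inequality, $\sum r_m=O(\sqrt Q)$. The step \eqref{defG} has derivative at most $1+Cr_m$ in $g_{m-1}$, and $O(r_m)$ in $V_m$. So $G(\cdot,\vartheta)$ is Lipschitz for the sup norm, with constant $e^{C\sqrt Q}$.

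Let $f$ be a function on the torus with $|f|\le1$ and with such a Lipschitz constant. Convolve it with the product Fej\'er kernel of order $H$. This changes $f$ uniformly by $O(e^{C\sqrt Q}Q\log H/H)=o(1)$. The result is a trigonometric polynomial with at most $(2H+1)^Q=n^{o(1)}$ terms, whose coefficients are bounded by $1$. By (C2), each nonconstant character, evaluated at $U+y\boldsymbol\tau$, has mean of modulus at most $2n^{1/200}/X=2n^{-1/200}$. Hence
\[
\EE f(U+y\boldsymbol\tau)-\EE f(V)\to0,
\]
where $V$ is uniform on the torus.

\smallskip\noindent\textbf{Step 2: diffusion limit.}
Run \eqref{defG} with $V+\lambda\boldsymbol\tau$ in place of $V$, for finitely many pairs $(\lambda,\vartheta)$ and the same uniform $V$. Each sequence $(g_m)$ is a martingale, with increments $O(r_m)$. For two of them, $g$ and $g'$, the $m$-th increments have conditional covariance
\[
2r_m^2\cos\big((\lambda-\lambda')\tau_m-g_{m-1}+g'_{m-1}\big)+O(r_m^3).
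\]
Place the $m$-th step at time $\mathfrak t(\tau_m)$. By (C1) and the diffusion approximation for martingales \cite[Theorem 7.4.1]{EK}, the sequences converge jointly to the solutions of
\begin{equation}\label{sdeg}
dg_{\lambda,\vartheta}=\Im\big[e^{i(\lambda\tau(t)-g_{\lambda,\vartheta})}\,dW\big],\qquad g_{\lambda,\vartheta}(0)=\vartheta,\qquad\tau(t)=1-e^{-\beta t/4},
\end{equation}
on $[0,t_*]$, where $t_*=\mathfrak t(\tau_*)$. The coefficients are smooth and Lipschitz. So the solution is unique, and has a version continuous in $\vartheta$.

Let $\mathbb G$ be the additive group generated by $1,\lambda_1,\dots,\lambda_d$. Together with Step 1, we have shown that
\[
\Gamma_n(y):=\big(G(U+(y+\lambda)\boldsymbol\tau,\vartheta)\big)_{\lambda\in\mathbb G,\,\vartheta\in2\pi\QQ}
\]
converges in law, in the product topology, to $\Gamma:=(g_{\lambda,\vartheta}(t_*))_{\lambda\in\mathbb G,\,\vartheta\in2\pi\QQ}$.

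\smallskip\noindent\textbf{Step 3: the initial phase decouples.}
Let $S$ be the shift $\lambda\mapsto\lambda+1$ on such arrays. Replacing $dW$ by $e^{i\tau(t)}dW$ preserves Wiener measure, and turns $\Gamma$ into $S\Gamma$. By the Riemann--Lebesgue lemma, the powers of multiplication by $e^{i\tau(t)}$ tend weakly to zero on $L^2[0,t_*]$. This Gaussian transformation is therefore mixing, and the law of $\Gamma$ is ergodic under $S$.

Let $(e^{i\vartheta_\infty},\Gamma)$ be a subsequential limit in law of $(e^{i\vartheta_n(y)},\Gamma_n(y))$. The laws of $y$ and $y+1$ are at total variation distance $1/X$. By (C3), it follows that $(e^{i\vartheta_\infty},S\Gamma)$ has the same law as $(e^{i\vartheta_\infty},\Gamma)$. So for bounded measurable $f_1,f_2$, the ergodic theorem gives
\[
\EE\big[f_1(e^{i\vartheta_\infty})f_2(\Gamma)\big]=\EE\Big[f_1(e^{i\vartheta_\infty})\frac1L\sum_{l<L}f_2(S^l\Gamma)\Big]\underset{L\to\infty}{\longrightarrow}\EE f_1(e^{i\vartheta_\infty})\,\EE f_2(\Gamma).
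\]
Thus $e^{i\vartheta_\infty}$ is independent of $\Gamma$.

Since $G$ is increasing in $\vartheta$ and the limit is continuous in $\vartheta$, the convergence in Step 2 is locally uniform in $\vartheta$. Using (C3) again, $(G_n(y+\lambda_i)-G_n(y))_i$ converges along the subsequence to $(g_{\lambda_i,\vartheta_\infty}(t_*)-g_{0,\vartheta_\infty}(t_*))_i$, where we may take $\vartheta_\infty$ independent of $W$.

For fixed $\vartheta$, the process $\alpha_\lambda=\lambda\tau(t)-g_{\lambda,\vartheta}+g_{0,\vartheta}$ satisfies
\[
d\alpha_\lambda=\lambda\tau'(t)\,dt-\Im\big[(e^{i\alpha_\lambda}-1)e^{-ig_{0,\vartheta}}\,dW\big].
\]
This is \eqref{sse}, driven by the complex conjugate of $\int ie^{-ig_{0,\vartheta}}dW$, which is a standard complex Brownian motion. Its law does not depend on $\vartheta$, so all subsequential limits agree.
\end{proof}

\subsection{Application to the two models}
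Fix $z_0\in I$ and take the energy $z_0[y]$, with $|y|\le2X$. From now on $\gamma$, $\Theta$ and $\tau$ are evaluated at $z_0$. By \eqref{zdep}, the step \eqref{step} becomes
\[
c\longmapsto c+i\gamma\big(c+e^{i(2\Theta+y\tau)}\bar c\big)+\Op(X^2n^{-3/2})|c| .
\]
In (J), split the sites $K<k\le n$ at $k_n$. This gives at most two pieces, on each of which $b$ has a prime period $q$. We attach the position $s=(k-\frac12)/n$ to the site $k$. In (S) there is one piece, made of the points $x_j\in(x_-,x_*]$, and we set $q=2$.

Divide each piece into groups of $q$ consecutive steps. Fewer than $q$ steps are left over. We discard them, since together they equal the identity up to $\Op(n^{-1/2})$. Let $\Phi(j)$ and $\tau(j)$ be the values of $2\Theta$ and $\tau$ at the first site of the $j$-th group, extended to real $j$ by the same formulas.

Replacing $\tau$ by $\tau(j)$ throughout a group costs $\Op(Xn^{-3/2})$. The product over the group then has the form \eqref{Pj}, with $d_j,v_j$ defined by the product of the main terms at $y=0$. That product has determinant one. It depends in a Lipschitz way on the quantities $\gamma$ and $\gamma e^{i(2\Theta-\Phi(j))}$ at the sites of the group, and
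\begin{equation}\label{dv}
d_j=i\sum_{\rm group}\gamma+\Op(n^{-1}),\qquad v_j=i\sum_{\rm group}\gamma\,e^{i(2\Theta-\Phi(j))}+\Op(n^{-1}).
\end{equation}
These quantities are $\Op(n^{-1/2})$, and they change by $\Op(n^{-3/2})$ from one group to the next. Moreover $\sum_{\rm group}\gamma\prec n^{-3/2}$, because $b$ has mean zero in (J) and alternates in (S). This proves the conditions on $d_j,v_j$ in \eqref{hyp}. The bound on $\tau'$ is immediate.

The conditions on $\Phi$ follow from the formulas for $\Phi'$ below. They also show that, at a fixed site, $\Phi'$ is monotone in $z_0$, with speed bounded below and range of length $\Op(1)$. Hence \eqref{ends} holds for $z_0$ outside a set of measure $\Op(n^{-1/3})$.

\smallskip\noindent\textbf{Model (J).}
Take $Q=(\log n)^{1/3}$. Here $\Phi'=-2q\theta$ and $\Phi''=2q^2\theta'$, with $\theta'(x)=\cot\theta/(2x)$. The angle $\theta$ stays in a compact subset of $(0,\pi/2)$. The resonances are the points where $\theta=\pi a/q$ for an integer $0<a<q/2$. So there are $M\le Q$ of them in all. Since $p=z_0\tan\theta$,
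\begin{equation}\label{tauJ}
\tau_m=1-\frac{z_0}{\rho(z_0)}\tan\frac{\pi a}q .
\end{equation}
Let $\hat b(a)=q^{-1}\sum_{\rm period}b_ke^{2\pi iak/q}$. By \eqref{dv}, $|v|=q|\hat b(a)|/P+\Op(n^{-1})$ at the resonance. Therefore
\[
\eps_m^2=\frac{|\hat b(a)|^2}{\sin(2\pi a/q)}+\Op(n^{-1/2}).
\]
The Fourier coefficients of the measure $\sum_{a\bmod q}|\hat b(a)|^2\delta_{2\pi a/q}$ are the autocorrelations in \eqref{white}. So this measure converges weakly to $\frac4\beta\frac{d\omega}{2\pi}$. The limit has no atoms, so the convergence is uniform over arcs, and $\max\eps_m\to0$.

Let $\theta_{\rm w}$ be the value of $\theta$ at the wall. Uniformly in $m$,
\[
\sum_{l\le m}2\pi\eps_l^2=\frac4\beta\int_{2\pi a/q}^{2\theta_{\rm w}}\frac{d\omega}{\sin\omega}+o(1)=\frac4\beta\log\frac{\tan\theta_{\rm w}}{\tan(\pi a/q)}+o(1)=\mathfrak t(\tau_m)+o(1).
\]
Proposition \ref{propres} thus applies to each piece, and the two products combine into one of the form \eqref{model}. Condition (C1) holds, since $q\to\infty$. Condition (C2) holds for $z_0$ outside a set of measure $o(1)$, by Lemma \ref{lemtan}. Condition (C3) holds with $\vartheta_n\equiv\pi$, because $c_n=i$.

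\smallskip\noindent\textbf{Model (S).}
Put $Y_0=\log\log T$ and $Q=Y_0^{4/5}$. Regard $x(j)=(j^2\log\log j)^{1/3}$ as a function of a real site index $j$. Then
\[
x'=\frac23\sqrt{\frac Lx},\qquad\text{where}\quad L=L(j)=(\log\log j)\Big(1+\frac1{2\log j\,\log\log j}\Big)^2 .
\]
The phase gained per site is
\begin{equation}\label{Omega}
\Omega(j):=\frac{d(2\Theta)}{dj}=\frac43\sqrt{\frac{L(E-x)}x},\qquad\text{and}\qquad\Omega'=-(1+o(1))\frac{\Omega E}{3j(E-x)}.
\end{equation}
On $[x_-,x_*]$ we have $j=n^{1+o(1)}$, $L=Y_0+O(1)$, and $cY_0^{1/2}\le\Omega\le CY_0^{3/4}$. As functions of the group index, $\Phi'=2\Omega$ and $\Phi''=4\Omega'$. The resonances are the points where $\Omega=\pi a$ for an integer $a$, and $a\le Q$. In particular $M\le Q$.

By \eqref{dv}, $v=i\gamma(1-e^{i\Omega})+\Op(n^{-1})$. So $\eps_m\prec n^{-1/2}$ for even $a$, while for odd $a$,
\[
2\pi\eps_m^2=(1+o(1))\,2\gamma^2\cdot\frac{2\pi}{|\Omega'|},\qquad\gamma^2=(1+o(1))\frac{x'}{\beta(E-x)} .
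\]
Between consecutive odd resonances $\Omega$ changes by a factor $1+o(1)$. By \eqref{Omega}, so do $x$, $E-x$, $\gamma^2$ and $\Omega'$. Such resonances are therefore $(1+o(1))2\pi/|\Omega'|$ sites apart, and at distance $o(T)$ from each other.

It follows that $\max\eps_m\to0$, and that $\sum_{l\le m}2\pi\eps_l^2$ is a Riemann sum. If $x$ is the position of the $m$-th resonance, then uniformly in $m$,
\[
\sum_{l\le m}2\pi\eps_l^2=\frac2\beta\int_{x_-}^{x}\frac{dx'}{E-x'}+o(1)=\mathfrak t(\tau_m)+o(1).
\]
Thus Proposition \ref{propres} applies, and (C1) holds. Condition (C2) holds for $z_0$ outside a set of measure $o(1)$, by Lemma \ref{lemCartan}.

For (C3), take $\vartheta_n(y)=\vartheta(z_0[y])$. If $z_0$ is uniform on $I$ and $y$ is uniform on $[0,X]$, then $z_0[y]$ is within $O(X/n)$ of uniform in total variation. Apply Proposition \ref{propwall}, with $\Lambda\to\infty$ slowly, and Markov's inequality. This gives (C3) uniformly for $z_0$ outside a set of measure $o(1)$.

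\begin{proof}[Proof of Proposition \ref{proposc}]
Let $z_0=z_0(n)$ avoid the exceptional sets above and converge to some $z\in I$. Then (C1)--(C3) hold with $\tau_*=\tau(s_*,z)$.

The main term in \eqref{model} has determinant one and norm $n^{o(1)}$, so its inverse also has norm $n^{o(1)}$. Hence, at the cut and at energy $z_0[y]$,
\[
2\arg c=2\varrho+G_n(y)+o(1)\pmod{2\pi},
\]
uniformly in $|y|\le2X$. Both $\arg c$ and $G_n$ are continuous in $y$, so their increments agree up to $o(1)$ as real numbers. With \eqref{zdep}, we get
\[
\varphi_n(z_0[y+\lambda])-\varphi_n(z_0[y])=\lambda\tau_*-G_n(y+\lambda)+G_n(y)+o(1).
\]
Proposition \ref{propBM} identifies the joint limit law of these increments for $y$ uniform on $[0,X]$. That law is continuous in $z$, so the convergence is uniform over non-exceptional $z_0$. Now average over $z_0\in I$. Since $z_0[y][\lambda]=z_0[y+\lambda]$, and $z_0[y]$ is asymptotically uniform on $I$ in total variation, the claim follows.
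\end{proof}

\section{The turning and wall regimes}\label{secturn}
For a solution $u$, define its ratio at the cut to be $u_{K+1}/u_K$ in (J), and $u'(x_*)/(\sqrt T\,u(x_*))$ in (S). Let $\mu_{\rm w}(z)$ be the ratio of the wall solution. Let $\mu_{\rm t}(z)$ be the ratio of the solution that satisfies the other boundary condition, which is $u_0=0$ in (J) and square integrability in (S).

These are Weyl functions. They are meromorphic and real on $\RR$, and both $\mu_{\rm t}$ and $-\mu_{\rm w}$ map the upper half-plane to itself. The poles of $\mu_{\rm t}$ are the eigenvalues of the part beyond $s_*$. A real $z$ is an eigenvalue exactly when $\mu_{\rm w}(z)=\mu_{\rm t}(z)$ in $\RR\cup\{\infty\}$.

Let $\omega_n(z)$ be the ratio of the wave $w$. As $n\to\infty$, it converges uniformly on $I$ to
\[
\omega(z)=e^{i\arccos(z/2\sqrt{s_*})}\quad\text{in (J)},\qquad\omega(z)=i\sqrt{z-s_*}\quad\text{in (S)}.
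\]
For real $z$, the definition of $c$ gives $\mu_{\rm w}=\Re(\bar cw\omega_n)/\Re(\bar cw)$. Therefore
\begin{equation}\label{frame}
\frac{\mu_{\rm w}-\bar\omega_n}{\mu_{\rm w}-\omega_n}=-\frac{\bar cw}{c\bar w}=-e^{i\varphi_n}.
\end{equation}

\begin{proof}[Proof of Proposition \ref{propturn}]
Let $\omega_*=\omega(z_*)$, and set
\[
F_{\rm w}=\frac{\mu_{\rm w}-\bar\omega_*}{\mu_{\rm w}-\omega_*},\qquad F_{\rm t}=\frac{\mu_{\rm t}-\omega_*}{\mu_{\rm t}-\bar\omega_*},\qquad F=F_{\rm w}F_{\rm t}.
\]
These functions are analytic on the closed upper half-plane, with modulus less than one inside and equal to one on $\RR$. Their continuous arguments $\psi_{\rm w}$, $\psi_{\rm t}$ and $\Psi_n=\psi_{\rm w}+\psi_{\rm t}$ are therefore increasing on $\RR$. The eigenvalues are the real solutions of $F=1$.

\smallskip\noindent\textbf{Proof of \eqref{slow}.}
Let $I'=[z_*-2\eta,z_*+2\eta]$. For small $\eta$ and large $n$, $\omega_n$ is as close as we wish to $\omega_*$ on $I'$. By \eqref{frame}, $\psi_{\rm w}-\varphi_n$ then stays within $\delta$ of a constant on $I'$. So the event in \eqref{slow} forces $\psi_{\rm t}(Z[\Lambda])-\psi_{\rm t}(Z[-\Lambda])>\delta$.

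The function $\psi_{\rm t}$ increases by $2\pi$ between consecutive poles of $\mu_{\rm t}$. By \eqref{weyl}, its total increase over $I'$ is at most $Cn\eta\,p(s_*,z_*)$, with $C$ absolute. By Fubini's theorem,
\[
\EE\big[\psi_{\rm t}(Z[\Lambda])-\psi_{\rm t}(Z[-\Lambda])\big]\le\frac1{2\eta}\cdot\frac{4\Lambda}{n\rho(z_*)}\cdot Cn\eta\,p(s_*,z_*)=2C\Lambda\kappa .
\]
Markov's inequality gives \eqref{slow}.

\smallskip\noindent\textbf{Proof of \eqref{anti}.}
Put $\zeta=z_*+i\eta$. We first find the limit of $\mu_{\rm t}(\zeta)$. For any fixed $R$, this number is the image of a point of the upper half-plane under a M\"obius map. That map is the transfer over the $R$ sites, or the length $R/\sqrt T$, just beyond the cut.

In (J), it converges as $n\to\infty$ to the $R$-th iterate of $\mu\mapsto\zeta/\sqrt{s_*}-1/\mu$. In (S), write the equation as a first order system for $(u,u'-Vu)$, and rescale $x-x_*$ by $\sqrt T$. Since $V$ is bounded, the coefficients converge locally uniformly to those of $u''=-(\zeta-s_*)u$. So the map converges to the backward transfer of this equation over length $R$.

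In both cases the limiting maps contract the closed upper half-plane to a point as $R\to\infty$. That point is their attracting fixed point, and it tends to $\omega_*$ as $\eta\to0$. Hence, for small $\eta$ and large $n$,
\[
|F(\zeta)|\le|F_{\rm t}(\zeta)|\le1/2 .
\]

Let $Z'$ have the Cauchy law with center $z_*$ and width $\eta$. If $f$ is harmonic in the unit disc and continuous up to the boundary, Poisson's formula for $f\circ F$ gives $\EE f(F(Z'))=f(F(\zeta))$. This is L\"owner's lemma: the law of $F(Z')$ is the harmonic measure of the circle seen from $F(\zeta)$. Its density with respect to normalized arc length is at most $3$. The density of $Z$ is at most $\pi$ times that of $Z'$. So the probability in \eqref{anti} is at most $\pi\cdot3\cdot8\delta/2\pi=12\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propwall}]
Define $\mu_{\rm w}$, $\omega_n$ and $\psi_{\rm w}$ as above, but at the point $x_-$ and with $\omega_*=i$. The poles of $\mu_{\rm w}$ are now the Dirichlet eigenvalues of $\cH$ on $[0,x_-]$. By \eqref{formbd}, only $O(x_-\sqrt T)=o(n)$ of them have $z$ in a given bounded set. Fubini's theorem then gives
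\[
\EE\big[\psi_{\rm w}(Z[\Lambda])-\psi_{\rm w}(Z[-\Lambda])\big]\to0 .
\]
By \eqref{frame}, $-e^{i(2\Theta(x_-)-\vartheta)}$ is the image of $e^{i\psi_{\rm w}}$ under a M\"obius map of the circle, determined by $\omega_n(z)$. These maps stay in a compact family, and have bounded derivative in $z$. So the oscillation of $2\Theta(x_-)-\vartheta$ on $[Z[-\Lambda],Z[\Lambda]]$ tends to zero in probability. The oscillation of $2\Theta(x_-)$ there is $O(\Lambda x_-/T)+o(1)=o(1)$, by \eqref{zdep}.
\end{proof}

\section{The characteristic polynomial -- proof of Theorem \ref{thmD}}\label{secD}
By approximation of densities in $L^1$, we may take $Z$ uniform on a compact interval $I\subset(-2,2)$. Put $y_k=n\rho(Z)(z_k-Z)$ and $h_n(w)=\sum_k(w-y_k)^{-1}$. Theorem \ref{thmJ} holds for every density, so $(Z,\{y_k\})$ converges in law to $(Z,\Sine)$ with independent components. Integrating over $Z$ for each $k$ gives
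\begin{equation}\label{tail}
\EE\sum_{|y_k|>L}y_k^{-2}\le C/L .
\end{equation}
Fix $R>0$ and let $w_R=iR\rho(Z)$. The ratio of determinants in the theorem is
\[
\prod_k\Big(1-\frac w{y_k}\Big)=e^{wh_n(w_R)}\,\Pi_{n,R}(w),\qquad\Pi_{n,R}(w)=\prod_k\Big(1-\frac w{y_k}\Big)e^{w/(y_k-w_R)} .
\]
The factors of $\Pi_{n,R}$ are $1+O(y_k^{-2})$ for large $y_k$, locally uniformly in $w$. By \eqref{tail}, $\Pi_{n,R}$ converges in law to the same product over $\Sine$. That product equals $e^{-wh(w_R)}\zeta_\beta(w)$, where $h=\zeta_\beta'/\zeta_\beta$.

We have $\operatorname{Var}N(\lambda)=O(\log(2+|\lambda|))$ by \cite{NV}. Integration by parts therefore gives
\[
\EE\big|h(iR)+\tfrac i2\big|\le\int\frac{\EE|N(\lambda)-\lambda/2\pi|}{R^2+\lambda^2}\,d\lambda\underset{R\to\infty}{\longrightarrow}0 .
\]
It remains to prove that, in probability as $n\to\infty$ and then $R\to\infty$,
\begin{equation}\label{hn}
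h_n(w_R)-\frac Z{2\rho(Z)}+\frac i2\longrightarrow0 .
\end{equation}

Let $S_n(\zeta)=n^{-1}\sum_k(\zeta-z_k)^{-1}$, and let $S$ be the same transform of the semicircle law. Then $\rho(Z)h_n(w_R)=S_n(Z+iR/n)$, and $S(z+i0)=(z-i\rho(z))/2$. Put $f(z)=(S_n-S)(z+iR/n)$. We must show that $f\to0$ in measure on $I$.

By Theorem \ref{thmJ} and \eqref{tail}, $\Im h_n(w_R)$ converges in law to $\Im h(w_R)$. So, in the double limit, $\Im f\to0$ in measure on every compact subinterval of $(-2,2)$. Now $\Im f/\pi$ is a difference of two probability densities on $\RR$, one of which converges in $L^1$ to the semicircle density. By Scheff\'e's argument, $\|\Im f\|_{L^1(\RR)}\to0$.

Finally, $f$ is analytic on the closed upper half-plane and is $O(|z|^{-2})$ at infinity. So $\Re f$ is, up to sign, the Hilbert transform of $\Im f$. Kolmogorov's inequality
\[
\big|\{|\Re f|>\delta\}\big|\le C\|\Im f\|_{L^1}/\delta
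\]
gives \eqref{hn}, and completes the proof. \qed

\appendix
\section{Independence of the frequencies}
\begin{lemma}\label{lemtan}
In model \textup{(J)}, condition \textup{(C2)} holds for $z_0\in I$ outside a set of measure $o(1)$.
\end{lemma}
\begin{proof}
For an odd prime $q$ and $q\nmid a$, let
\[
t_q(a)=i\tan\frac{\pi a}q=\frac{e^{2\pi ia/q}-1}{e^{2\pi ia/q}+1}.
\]
This is an algebraic integer, because the denominator is a cyclotomic unit. Its conjugates are the $t_q(a')$, which have modulus at most $q$.

We claim that the $t_q(a)$, $0<a<q/2$, are linearly independent over $\QQ$. A relation can be written as $\sum_{a=1}^{q-1}f(a)t_q(a)=0$, with $f$ rational and odd modulo $q$. Applying the Galois group gives $\sum_af(a)t_q(al)=0$ for all $l$ prime to $q$. Multiply by $\chi(l)$, for an odd Dirichlet character $\chi$, and sum over $l$. We get
\[
\Big(\sum_af(a)\bar\chi(a)\Big)\Big(\sum_l\chi(l)t_q(l)\Big)=0 .
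\]
We have $\tan x=\cot x-2\cot2x$, and $\sum_l\chi(l)\cot(\pi l/q)=\frac{2q}\pi L(1,\chi)$. So the second factor equals $i(1-2\bar\chi(2))\frac{2q}\pi L(1,\chi)$, which is nonzero by Dirichlet's theorem. Thus $f$ is orthogonal to all odd characters, and being odd it vanishes.

For two distinct primes $q,q'$, the union of the two families is still independent. Indeed, the two cyclotomic fields intersect in $\QQ$, and each half of a relation is purely imaginary, so each half vanishes.

The angles $\theta_m=\pi a/q$ of the resonances are distinct, since $\theta$ is strictly monotone in the position. So for $k$ as in (C2), the number $A=\sum k_m\tan\theta_m$ is nonzero. Moreover $iA$ is an algebraic integer of degree at most $Q^2$, with conjugates bounded by $Q^2H$. Its norm has modulus at least one, so
\[
|A|\ge(Q^2H)^{-Q^2}=\exp(-O(Q^{8/3}))=n^{-o(1)}.
\]
By \eqref{tauJ}, $\sum k_m\tau_m=\sum k_m-Az_0/\rho(z_0)$. If $\sum k_m=0$, this has modulus at least $n^{-o(1)}$. Otherwise its modulus is at least $c\,|\rho(z_0)/z_0-A/\sum k_m|$. The derivative of $\rho(z)/z$ is bounded away from zero, so (C2) then fails for this $k$ only on a set of measure $O(n^{-1/200})$. There are at most $(2H+1)^Q=n^{o(1)}$ integer vectors indexed by the possible angles, and a union bound finishes the proof.
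\end{proof}

For model (S) we use Cartan's estimate \cite[Lecture 11, Theorem 4]{Lev}. Let $f$ be analytic in $|Y|\le2eR$ with $|f(0)|=1$, and let $\eta>0$ be small. Then
\[
\log|f(Y)|\ge-\log(15e^3/\eta)\,\log\max_{|Y'|\le2eR}|f(Y')|
\]
for $|Y|\le R$, outside a union of discs whose radii sum to at most $\eta R$.

\begin{lemma}\label{lemCartan}
In model \textup{(S)}, condition \textup{(C2)} holds for $z_0\in I$ outside a set of measure $o(1)$.
\end{lemma}
\begin{proof}
We use the variable $Y=\log\log E$. For $z_0\in I$ we have $Y=Y_0+o(1)$ and $dY/dz_0\asymp e^{-Y_0}$. Put $A_a=(3\pi a/4)^2$ for $1\le a\le Q$. By \eqref{Omega}, at the resonance $\Omega=\pi a$,
\[
x=\frac{EL}{L+A_a},\qquad\tau=1-\sqrt{\frac{A_a}{A_a+L}} .
\]
In terms of $v=\log j$, the first equation reads
\[
v=\tfrac32e^Y-\tfrac12\log\log v+\tfrac32\log\frac L{L+A_a},\qquad L=(\log v)\Big(1+\frac1{2v\log v}\Big)^2 .
\]
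Let $Y$ be complex, with $|Y-Y_0|\le1$. On the disc $|v-\frac32e^Y|\le Y_0$, the last two terms are $O(\log Y_0)$ and have derivative $o(1)$. So the equation has a unique solution in this disc, which is analytic in $Y$. For real $Y$, any actual resonance lies in the disc and hence equals this solution. The corresponding value of $L$ is an analytic function
\[
L_a(Y)=Y+\log\tfrac32+O(Y_0e^{-Y_0}).
\]

Fix integers $(k_a)_{a\le Q}$, not all zero, with $|k_a|\le H$. Let
\[
f(Y)=\sum_ak_a\Big(1-\sqrt{\frac{A_a}{A_a+L_a(Y)}}\Big),
\]
and define $f_0$ in the same way with $Y+\log\frac32$ in place of $L_a(Y)$. Since $QH=e^{o(Y_0)}$, on the disc $|Y-Y_0|\le1$ we have $|f|\le e^{Y_0}$ and $|f-f_0|\le e^{-Y_0/2}$.

Next we bound $f_0$ from below. Put $\sigma_a=(A_a+Y_0+\log\frac32)^{-1}$. For $l\ge1$,
\[
f_0^{(l)}(Y_0)=C_l\sum_ak_a\sqrt{A_a}\,\sigma_a^{l+1/2},\qquad|C_l|\ge\tfrac12 .
\]
The $\sigma_a$ lie in $[Y_0^{-2},1]$ and are separated by at least $Y_0^{-4}$. Invert this Vandermonde system by Lagrange interpolation. Since some $k_a$ is a nonzero integer, we get
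\[
\max_{1\le l\le Q}|f_0^{(l)}(Y_0)|\ge Y_0^{-CQ}.
\]
By Cauchy's estimates, there is $Y_1$ with $|Y_1-Y_0|\le1/20$ and $|f_0(Y_1)|\ge Y_0^{-C'Q}=e^{-o(Y_0)}$. Hence $|f(Y_1)|\ge e^{-Y_0}$.

Apply Cartan's estimate to $f/f(Y_1)$, centered at $Y_1$, with $R=1/10$ and $\eta=e^{-Y_0^2}$. For real $Y$ with $|Y-Y_0|\le1/20$, outside a set of measure at most $e^{-Y_0^2}$,
\[
|f(Y)|\ge\exp(-CY_0^3)\ge n^{-1/200}.
\]
There are at most $(2H+1)^Q=\exp(O(Y_0^{4/3}))$ vectors $k$. So the exceptional set of $z_0$ has measure at most $\exp(O(Y_0^{4/3})-Y_0^2)$, which tends to zero.
\end{proof}

\end{document}
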